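\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\CH}{\mathcal H}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
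\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}

\title[Localization of the invariant index]
{Localization of the invariant index and quantization of proper Hamiltonian actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the invariant Riemann-Roch number of a proper cocompact Hamiltonian action of an arbitrary Lie group. It is a finite sum of Riemann-Roch numbers of reduced spaces at explicit coadjoint orbits. As an application we prove the quantization conjecture of Hochs and Landsman whenever the zero level of the moment map is non-empty. We do not pass to a power of the line bundle, and zero may be a singular value. If the identity component of the group is amenable, we show that quantization commutes with reduction in the $K$-homology of the orbit space, with no compactness assumption.
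\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the localization of the invariant part of the index of a Dirac operator. One perturbs the operator so that it becomes invertible on invariant sections away from a subset, and the invariant index is then carried by that subset. For a Hamiltonian action of a group $G$ on a manifold $M$ with prequantizing line bundle $L$, the subset is expected to be the zero level of the moment map $\mu$. This leads to the equality
\begin{equation}\label{QR}
RR^G_K(M,L)=RR_K(M_G,L_G)\in R(K),
\end{equation}
where $M_G=\mu^{-1}(0)/G$ and $K$ is a compact group whose action commutes with that of $G$.

Fujita, Furuta and Yoshida \cite{FFY} introduced an invariant local index and proved a vanishing theorem for it for circle actions. From this they deduced \eqref{QR} when $G$ is a torus, $M$ is closed and $0$ is a regular value. Their vanishing theorem was extended to tori in \cite{Fu}. For compact $G$ and closed $M$ the equality is the conjecture of Guillemin and Sternberg \cite{GS}. It was proved by Meinrenken \cite{Me} and, for singular values, by Meinrenken and Sjamaar \cite{MS}; see also \cite{TZ,Pa1,PV}. Ma and Zhang \cite{MaZ} treated compact groups and proper moment maps.

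For non-compact groups Landsman \cite{La} and Hochs and Landsman \cite[Conjecture~1.1]{HL} conjectured \eqref{QR}, with $K$ trivial, when $G$ is unimodular, the action is proper, $M/G$ is compact and $0$ is a regular value. In \cite{HL} this is proved for groups with a cocompact discrete normal subgroup. Mathai and Zhang \cite{MZ} proved it when the Lie algebra $\g$ has an invariant inner product. For general $G$ they proved it with $L$ replaced by a sufficiently large power $L^p$. Hochs and Mathai \cite{HM1,HM2} extended this asymptotic result to non-cocompact actions and to spin$^c$ manifolds.

In this paper we determine the left hand side of \eqref{QR} for every Lie group acting properly and cocompactly. Let $\fr$ be the radical of $\g$. Our main theorem (Theorem~\ref{main}) is the formula
\[
RR^G_K(M,L)=\sum_{G\xi}RR_K(M_\xi,L\otimes E_\xi).
\]
The sum runs over the strongly elliptic orbits in $(\g/\fr)^*$, and $M_\xi$ is the reduced space at $\xi$. The graded representation $E_\xi$ is an explicit part of $\wedge^\bullet(\g/\g_\xi)$, which vanishes for all but finitely many orbits. It follows that \eqref{QR} holds whenever $\mu^{-1}(0)$ is non-empty, and also whenever the identity component of $G$ is amenable (Corollary~\ref{HLcor}). Neither unimodularity nor regularity of the value $0$ is needed. In the remaining case \eqref{QR} can fail, and the formula gives the exact defect.

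For groups with amenable identity component we also remove all compactness assumptions. We show for every proper Hamiltonian action that the class of the Dirac operator on invariant sections, in the $K$-homology of $M/G$, is the push-forward of the class of $M_G$ (Corollary~\ref{amenable}).

We use the perturbation of Tian and Zhang \cite{TZ}. As in \cite{HM1,Br}, it is built from an equivariant map $M\to\g$. Mathai and Zhang point out that they need large powers because a pointwise estimate at the zeros of the perturbation is not available \cite[Remark~3.3]{MZ}. We prove such an estimate for an arbitrary equivariant map (Theorem~\ref{vanishing}). For compact groups, positivity conditions of the same kind appear in \cite{TZ,Pa1,PV}, and a different use of $K$-homology appears in \cite{So}. We then localize in stages along a chain of ideals of $\g$. The last step uses cross-sections over the strongly elliptic set, which go back to Weinstein \cite{We}, Hochs \cite{Ho} and Paradan \cite{Pa2} for semisimple and reductive groups. No earlier case of \eqref{QR} is used.

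We give no formula for non-cocompact actions of non-amenable groups, and we do not treat the conjecture of \cite{HM1}, which concerns an index depending on a family of inner products. Proposition~\ref{elliptic} shows that cocompact actions with non-empty zero level are rather restricted. We do not attempt to classify them.

Section~2 contains the vanishing theorem. In Section~3 we define the invariant local index and give its formal properties. In Section~4 we prove the localization in stages for Hamiltonian actions. In Section~5 we identify the contribution of the zero level, for both regular and singular values. In Section~6 we prove the main theorem.

\section{Vanishing theorem for $G$-acyclic maps}

Let $G$ be a Lie group with at most countably many components and $K$ a compact Lie group. Suppose that $G\times K$ acts properly on a manifold $M$. The words \emph{invariant} and \emph{equivariant} refer to $G\times K$ unless a group is specified, and $K$ acts trivially on $\g$. A $G$-invariant subset is \emph{cocompact} if its image in $M/G$ is compact. By properness every equivariant vector bundle, for example $M\times\g$, has invariant metrics and connections.

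Fix a complete invariant Riemannian metric. Let $W$ be an equivariant $\Z/2$-graded Hermitian Clifford module bundle with $c(u)^2=-|u|^2$ and with an invariant Clifford connection $\nabla$.

\subsection{Dirac operator on invariant sections}
Let $dg$ be a right Haar measure, and write $d(hg)=\Delta(h)dg$. Take a smooth $K$-invariant function $\chi\ge0$, whose support meets each cocompact set in a compact set, such that $\int_G\chi(gx)dg=1$. Put $\lambda(x)=\int_G\chi(gx)\Delta(g)^{-1}dg$, so that $\lambda(gx)=\Delta(g)\lambda(x)$. For a $G$-invariant function $F$ with cocompact support we put
\[
\int_{M/G}F=\int_M\chi F\lambda\,dx .
\]
By Fubini's theorem $\int_Mf\lambda\,dx=0$ if $f$ has compact support and $\int_Gf(gx)dg=0$ for all $x$. Let $\dv$ be the divergence for $\lambda\,dx$. Applying the last remark to $f=z(\chi)$ we obtain
\begin{equation}\label{stokes}
\int_{M/G}\dv z=0
\end{equation}
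for every $G$-invariant vector field $z$ with cocompact support.

Let $\Gamma_c(W)^G$ be the space of smooth $G$-invariant sections with cocompact support, and $\CH$ its completion for $\|s\|^2=\int_{M/G}|s|^2$. By \eqref{stokes} the operator
\[
D=\sum_jc(e_j)\nabla_{e_j}+\tfrac12c(\operatorname{grad}\log\lambda)
\]
is symmetric on $\Gamma_c(W)^G$. For an equivariant map $\phi\colon M\to\g$ we put
\[
v(x)=\phi(x)_M(x),\qquad D_t=D+it\,c(v),
\]
where $X_M$ is the vector field generated by $X\in\g$.

The wave group of $D_t$ has propagation speed one and preserves $\Gamma_c(W)^G$. Hence $D_t$ is essentially self-adjoint on $\CH$ by Chernoff's argument \cite{Ch}. The operator $\mu^W(X)=\nabla_{X_M}-\mathcal L_X$ has order zero, and $\nabla_{X_M}s=\mu^W(X)s$ for $G$-invariant $s$. Therefore $D_t$ acts on $G$-invariant sections as an elliptic operator on each slice. In particular $a(D_t\pm i)^{-1}$ is compact for $a\in C_0(M/G)$.

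\subsection{$G$-acyclic maps}
An element $\beta$ of a stabilizer algebra $\g_x$ acts semisimply, with imaginary eigenvalues, on $T_xM$, $\g$ and $W_x$. For a real representation $V$ we denote by $|\beta|_V$ the sum of the absolute values of the eigenvalues of $\beta$ on $V\otimes\C$. The \emph{weights} of $\beta$ on a complex representation are the eigenvalues of $-i\beta$. Let $w(x,\beta)$ be the smallest weight on $W_x$, and put
\[
d(x,\beta)=w(x,\beta)+\tfrac12|\beta|_{T_xM}-\tfrac12|\beta|_\g .
\]

\begin{definition}
The map $\phi$ is \emph{$G$-acyclic at $x$} if either $v(x)\ne0$, or $v(x)=0$ and $d(x,\phi(x))>0$.
\end{definition}

\begin{theorem}\label{vanishing}
Suppose that $\phi$ is $G$-acyclic at $x$. Then there are a $G$-invariant neighborhood $U$ of $x$ and $\delta>0$ such that
\[
\|D_ts\|^2\ge\delta t\|s\|^2
\]
for all large $t$ and all $s\in\Gamma_c(W)^G$ supported in $U$. The estimate is locally uniform in smooth families of the data.
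\end{theorem}

The following lemma will be used to verify the hypothesis.

\begin{lemma}\label{constancy}
Let $x$ be a point of a linear slice at $p$, and let $\beta\in\g_x$. Then $\beta\in\g_p$ and $d(x,\beta)=d(p,\beta)$.
\end{lemma}
\begin{proof}
The torus generated by $\beta$ lies in $G_p$ and fixes the segment from $p$ to $x$. Its representations on the fibers of $TM$ and $W$ are constant along this segment.
\end{proof}

\subsection{Key proposition}
For $s\in\Gamma_c(W)^G$ we have $\nabla_vs=\mu^W(\phi)s$. Expanding the square we obtain
\begin{equation}\label{square}
\|D_ts\|^2=\|Ds\|^2+t^2\bigl\||v|s\bigr\|^2+t\la Rs,s\ra,
\end{equation}
where $R$ is the Hermitian part of the bundle endomorphism
\[
i\sum_jc(e_j)c(\nabla_{e_j}v)-2i\mu^W(\phi).
\]
This endomorphism involves the derivative of $\phi$, over which we have no control. The next proposition shows that its effect is exactly compensated. We write $|A|=(A^*A)^{1/2}$.

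\begin{proposition}\label{key}
Let $x$ be a zero of $v$. Put $\beta=\phi(x)$ and $A=(\nabla v)_x$. Then $R_x+\tr|A|\ge2d(x,\beta)$.
\end{proposition}
\begin{proof}
Write $T_xM=T'\oplus T''$, where $T'\cong\g/\g_x$ is tangent to the orbit and $T''$ is its orthogonal complement. Let $\beta_T=\beta'\oplus\beta''$ be the action of $\beta$. We have $Au=\beta_Tu+(d\phi(u))_M(x)$. Moreover $A|_{T'}=0$, since $v$ vanishes on the orbit. Hence $A|_{T''}=\ell+\beta''$ for a linear map $\ell\colon T''\to T'$. Since $v$ is invariant, $\ell\beta''=\beta'\ell$.

For a skew-symmetric $S$ put $\gamma(S)=\frac14\sum c(e_j)c(Se_j)$. Then $[\gamma(S),c(u)]=c(Su)$ and $\|\gamma(S)\|=\frac14\tr|S|$. The endomorphism $\mu^W(\beta)_x$ is the action of $\beta$ on $W_x$. It is therefore equal to $\gamma(\beta_T)+i\kappa$, where $\kappa$ is Hermitian and commutes with the Clifford multiplication. Each eigenspace of $\kappa$ is a Clifford module, so the least eigenvalue $\kappa_0$ of $\kappa$ satisfies
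\[
w(x,\beta)=\kappa_0-\tfrac14|\beta|_{T_xM}.
\]
The definition of $R$ now gives
\[
R_x=2i\gamma(S)+2\kappa,\qquad
S=A-A^*-\beta_T=\begin{pmatrix}-\beta'&\ell\\-\ell^*&\beta''\end{pmatrix}.
\]
The off-diagonal blocks of $S^2$ vanish because $\ell\beta''=\beta'\ell$. Thus $\tr|S|=\tau'+\tau''$ and $\tr|A|=\tau''$, where
\[
\tau'=\tr(|\beta'|^2+\ell\ell^*)^{1/2},\qquad
\tau''=\tr(|\beta''|^2+\ell^*\ell)^{1/2}.
\]
The map $\ell$ sends each eigenspace of $|\beta''|$ to the eigenspace of $|\beta'|$ with the same eigenvalue. On these two spaces $\ell^*\ell$ and $\ell\ell^*$ have the same non-zero eigenvalues, with multiplicities. It follows that
\[
\tau''-\tau'=|\beta|_{T''}-|\beta|_{T'},
\]
which does not depend on $\ell$. We obtain
\[
R_x+\tr|A|\ge2\kappa_0+\tfrac12(\tau''-\tau')=2w(x,\beta)+|\beta|_{T''}.
\]
Finally $\beta=\phi(x)$ is fixed by $G_x$, so it is central in $\g_x$. Hence $|\beta|_{T'}=|\beta|_\g$, and the right hand side is $2d(x,\beta)$.
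\end{proof}

\subsection{Proof of Theorem~\ref{vanishing}}
If $v(x)\ne0$, the estimate follows from \eqref{square}. Suppose that $v(x)=0$. Let $A=I|A|$ be the polar decomposition, which is $G_x$-equivariant. By Proposition~\ref{key} there is $r\in(0,1)$ with $R_x+r\tr|A|>0$. Extend $rI^*$ to a $G$-invariant section $\Theta$ of $\operatorname{End}(TM)$, and put $z=\Theta v$. Then $(\dv z)(x)=r\tr|A|$. Hence on a small $G$-invariant neighborhood $U$ of $x$ we have $|z|\le|v|$ and $R+\dv z\ge2\delta$ for some $\delta>0$.

Let $s$ be supported in $U$. By \eqref{stokes},
\[
t\int_{M/G}(\dv z)|s|^2=-2t\operatorname{Re}\la\nabla_zs,s\ra
\le\|\nabla s\|^2+t^2\bigl\||v|s\bigr\|^2 .
\]
The Lichnerowicz formula gives $\|Ds\|^2\ge\|\nabla s\|^2-C_0\|s\|^2$ with $C_0$ independent of $s$ and $t$. With \eqref{square} we conclude that $\|D_ts\|^2\ge(2\delta t-C_0)\|s\|^2$. The pointwise inequalities used here persist under small changes of the data, which gives the uniformity.\qed

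\section{Invariant local index}

We use the description of the $K$-equivariant $K$-homology $K_0^K(X)$ of a locally compact space $X$ by $E$-theory \cite{HG,HK}. Its elements are homotopy classes of equivariant graded asymptotic morphisms from $C_0(\R)\otimes C_0(X)$ to the compact operators on a graded Hilbert space. Here $C_0(\R)$ is graded by parity. The class $[D]\in K_0^K(M/G)$ is represented by $f\otimes a\mapsto f(\epsilon D)a$ with $\epsilon\to0$. For compact $X$ the map to a point induces $\ind\colon K_0^K(X)\to R(K)$. If $M/G$ is compact, then $\ind[D]$ is the graded kernel of $D$ on $\CH$.

\subsection{Definition of the local index}
Let $Z$ be a closed invariant subset outside which $\phi$ is $G$-acyclic. For $t\ge1$ put
\[
\alpha_t(f\otimes a)=f(t^{-1/4}D_t)\,a,\qquad f\in C_0(\R),\ a\in C_0(M/G).
\]
For smooth $a$ the commutator $[D_t,a]=c(da)$ does not depend on $t$. Hence $\alpha_t$ is an asymptotic morphism. To see its continuity in $t$, take $a$ and the Fourier transform of $f$ with compact support. By finite propagation speed only a cocompact set is then involved, and $v$ is bounded on it.

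Let $a$ be smooth and compactly supported in a set $U$ as in Theorem~\ref{vanishing}. For $s=(t^{-1/4}D_t\pm i)^{-1}s'$ we have
\[
(\delta t)^{1/2}\|as\|\le\|D_t(as)\|\le C_0t^{1/4}\|s'\|.
\]
These resolvents generate $C_0(\R)$. By a partition of unity, $\|\alpha_t(f\otimes a)\|\to0$ for all $f$ and all $a$ vanishing on $Z/G$. So $\alpha_t$ factors through $C_0(\R)\otimes C_0(Z/G)$.

\begin{definition}
We denote the resulting class by $[M,W,\phi]_Z\in K_0^K(Z/G)$. If $Z$ is cocompact, we define the \emph{invariant local index} by
\[
\ind_K^G(M,W,\phi)=\ind[M,W,\phi]_Z\in R(K).
\]
\end{definition}

\begin{proposition}\label{formal}
The class $[M,W,\phi]_Z$ has the following properties.
\begin{enumerate}
\item If $Z\subset Z'$, its push-forward is $[M,W,\phi]_{Z'}$. For $Z'=M$ it is $[D]$.
\item It is invariant under smooth deformations of the metric, $W$ and $\phi$ for which $\phi$ stays $G$-acyclic outside $Z$. It is unchanged if an invariant odd Hermitian endomorphism is added to $D$.
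\item It is unchanged if $M$ is replaced by an invariant open neighborhood of $Z$ with a complete invariant metric.
\end{enumerate}
In particular $\ind_K^G(M,W,\phi)$ does not depend on the cocompact set $Z$.
\end{proposition}
\begin{proof}
The first assertion of (1) is clear. For (2) we carry out the construction with a parameter in $[0,1]$, using the uniformity in Theorem~\ref{vanishing}. This gives a homotopy of asymptotic morphisms. The family $u\phi$, $0\le u\le1$, then gives the second assertion of (1). For (3) we may assume by (2) that the two metrics agree near $Z$. A compactly supported function on $Z/G$ has an extension $a$ compactly supported in the region where they agree. If the Fourier transform of $f$ has compact support, then for large $t$ the two operators $\alpha_t(f\otimes a)$ coincide by finite propagation speed.
\end{proof}

Any invariant metric becomes complete after an invariant conformal change. We make such changes without further mention.

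\subsection{Product formula and induction}
In this subsection we assume that $v$ has no zeros outside a cocompact set $Z$.

\begin{lemma}\label{product}
Let $C$ be a compact Lie group and $Q\to M$ an equivariant principal $C$-bundle. Let $Y$ be a closed $C$-manifold with a $C$-equivariant graded Clifford module bundle $W_Y$ and Dirac operator $D_Y$. Put $\pi\colon F=Q\times_CY\to M$. Then
\[
\ind_K^G(F,W\otimes W_Y,\phi\circ\pi)=\ind_K^G\bigl(M,W\otimes(Q\times_C\ker D_Y),\phi\bigr),
\]
where the tensor products and $\ker D_Y$ are graded.
\end{lemma}
\begin{proof}
After enlarging $Z$ we may multiply $\phi$ by an invariant cut-off function which vanishes near the zeros of $v$ and equals $1$ outside $Z$. Let $\vartheta$ be an invariant connection form on $Q$, and $\phi_Q$ the vector field on $Q$ defined by the original map $\phi$. Subtract from $\vartheta$ the form $\rho|v|^{-2}\la v,\cdot\ra\,\vartheta(\phi_Q)$. Here $v$ is the original vector field, and $\rho$ is an invariant function which vanishes near its zeros and equals $1$ on the support of the cut-off function. For the new connection the vector field on $F$ defined by the new map is horizontal.

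Up to a term of order zero independent of $t$, the perturbed operator on $F$ is now $D_t^h+D_Y$, where the horizontal operator $D_t^h$ anti-commutes with $D_Y$. The fiberwise kernel of $D_Y$ and its orthogonal complement are preserved by $D_t^h$ and by $C_0(M/G)$. The kernel gives the right hand side. On the complement $D_Y^2$ has a positive lower bound, and the family $D_t^h+rD_Y$, $1\le r\le\infty$, gives a homotopy to zero. This homotopy factors through $C(Z/G)$, because the square of the operator increases with $r$.
\end{proof}

\begin{lemma}\label{induction}
Suppose that $M=G\times_{G'}N$ for a closed subgroup $G'$ and a $G'\times K$-manifold $N$, and that $\phi(N)\subset\g'$. Then
\[
\ind_K^G(M,W,\phi)=\ind_K^{G'}(N,W|_N,\phi|_N).
\]
\end{lemma}
\begin{proof}
Choose a $G'\times K$-invariant complement of $N\times\g'$ in $N\times\g$, and a metric for which it generates the normal bundle of $N$. Restriction identifies $G$-invariant sections on $M$ with $G'$-invariant sections on $N$. The two norms differ by a positive weight function, and normal derivatives of $G$-invariant sections have order zero. So the two perturbed operators are unitarily equivalent up to a term of order zero independent of $t$.
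\end{proof}

\section{The case of Hamiltonian action}

Suppose that $M$ has an invariant symplectic form $\omega$ and an equivariant moment map $\mu\colon M\to\g^*$, with $d\la\mu,X\ra=\omega(X_M,\cdot)$. An equivariant Hermitian vector bundle $L$, possibly graded, is a \emph{moment bundle} if every $\beta\in\g_x$ acts on $L_x$ by the scalar $i\la\mu(x),\beta\ra$ (cf.\ \cite{MS}). The main example is a prequantizing line bundle, which we normalize to have curvature $-i\omega$ and $\mu^L=i\mu$.

Take an invariant compatible almost complex structure $J$ and put
\[
W=\wedge^{0,\bullet}T^*M\otimes L\cong\wedge_\C^\bullet TM\otimes L .
\]
We write $[M,L]\in K_0^K(M/G)$ for the class $[D]$. If $M/G$ is compact we put $RR_K^G(M,L)=\ind[M,L]$. For trivial $K$ this is the invariant index of Mathai and Zhang \cite[Definition~2.4 and (4.3)]{MZ}. For unimodular $G$, Bunke's appendix to \cite{MZ} identifies that index with the left hand side of the conjecture of Hochs and Landsman.

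\subsection{Local classes attached to ideals}
Let $\fa$ be a $G$-invariant ideal of $\g$, and put $Z_\fa=\{x\mid\mu(x)|_\fa=0\}$. Let $U_\fa$ be the interior of the set of points $x$ such that $\mu(x)$ vanishes on $\fa\cap\g_x$. In the situation of Lemma~\ref{constancy} the function $\la\mu,\beta\ra$ is constant on the segment from $p$ to $x$. Hence $U_\fa$ is a neighborhood of $Z_\fa$.

Choose an equivariant map $\phi\colon U_\fa\to\fa$ with $\la\mu,\phi\ra>0$ outside $Z_\fa$. For example, take the dual of $\mu|_\fa$ for an invariant metric on $M\times\fa$. Then $v$ has no zeros in $U_\fa\smallsetminus Z_\fa$. For any equivariant bundle $L$ we put
\[
[M,L]_\fa=[U_\fa,W,\phi]_{Z_\fa}\in K_0^K(Z_\fa/G).
\]
The admissible maps $\phi$ form a convex set. By Proposition~\ref{formal} the class depends only on the germ of the Hamiltonian data along $Z_\fa$. Note that $[M,L]_0=[M,L]$.

A Lie algebra is \emph{amenable} if its quotient by its radical is compact. For $\g$ this is equivalent to the amenability of the identity component of $G$. The main result of this section is the following.

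\begin{theorem}\label{stages}
Let $L$ be a moment bundle. Let $\fa\subset\fb$ be $G$-invariant ideals such that $\fa$ is solvable and $\fb$ is amenable. Then $[M,L]_\fa$ is the push-forward of $[M,L]_\fb$ by the inclusion $Z_\fb/G\subset Z_\fa/G$.
\end{theorem}

\subsection{Estimate of the weights}
For a complex representation $V$ let $\beta^+(V)$ and $\beta^-(V)$ be the sums of the absolute values of the positive and of the negative weights of $\beta$. Then $\beta^+(V)+\beta^-(V)=\frac12|\beta|_V$. For a moment bundle we therefore have
\begin{equation}\label{dformula}
d(x,\beta)=\la\mu(x),\beta\ra+\beta^+(T_xM)-\tfrac12|\beta|_\g .
\end{equation}

\begin{remark}
Formula \eqref{dformula} uses only $J$ and the weight of $L$. For $G=S^1$ it shows that a constant map $\phi$ is $G$-acyclic near a fixed component on which it acts on $L$ with positive weight. This is the counterpart of the vanishing theorem \cite[Theorem~6.1]{FFY}.
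\end{remark}

For $\xi\in\g^*$ we give $\g/\g_\xi$ the symplectic form $\omega_\xi(X,Y)=\la\xi,[X,Y]\ra$. A symplectic representation of a compact group is regarded as a complex representation by means of an invariant compatible complex structure. Its isomorphism class does not depend on this choice.

\begin{lemma}\label{lower}
Let $p\in M$, $\xi=\mu(p)$ and $\h=\g_p$. For $\beta\in\h$ we have
\[
d(p,\beta)\ge e(\beta):=\la\xi,\beta\ra-\beta^-(\g/\g_\xi)-\tfrac12|\beta|_\h .
\]
\end{lemma}
\begin{proof}
We have $\omega(X_M,Y_M)(p)=\la\xi,[X,Y]\ra$. Hence the tangent space of the orbit is the sum of the isotropic subspace $\g_\xi/\h$ and a $G_p$-invariant symplectic subspace isomorphic to $\g/\g_\xi$. It follows that $T_pM$ contains $\g/\g_\xi\oplus(\g_\xi/\h)\otimes\C$ as a complex $G_p$-representation. Thus
\[
\beta^+(T_pM)\ge\beta^+(\g/\g_\xi)+\tfrac12|\beta|_{\g_\xi/\h}
=\tfrac12|\beta|_{\g/\h}-\beta^-(\g/\g_\xi).
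\]
Now use \eqref{dformula}.
\end{proof}

\subsection{Proof of Theorem~\ref{stages}}
The radical of $\fb$ and the terms of its derived series are $G$-invariant ideals. Inserting their sums with $\fa$ between $\fa$ and $\fb$, we may assume that $\fb/\fa$ is abelian or compact semisimple.

Take an invariant metric on $M\times\fb$. In the semisimple case we choose it so that the quotient metric on $\fb/\fa$ is minus the Killing form. Write the dual of $\mu|_\fb$ as $\phi_0+\psi$, with $\phi_0(x)\in\fa$ and $\psi(x)$ orthogonal to $\fa$. Put $\phi_u=\phi_0+u\psi$. The map $\phi_0$ defines $[M,L]_\fa$, and $\phi_1$ defines $[M,L]_\fb$. By Proposition~\ref{formal} it is enough to prove the following claim.

\emph{Every $p\in Z_\fa$ has a neighborhood in which $\phi_u$ is $G$-acyclic outside $Z_\fb$ for all $0<u\le1$.}

We have $\la\mu,\phi_u\ra=|\phi_0|^2+u|\psi|^2$, which is positive outside $Z_\fb$. So if $p\in Z_\fb$, we can take the neighborhood $U_\fb$.

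Suppose that $p\notin Z_\fb$. We use the notation of Lemma~\ref{lower} and denote images in $\g/\fa$ by a bar. Since $\xi$ vanishes on the ideal $\fa$, we have $[\fa,\g]\subset\fa\subset\g_\xi$. Also $\h\cap\fa$ is a solvable ideal of the compact Lie algebra $\h$, so it is central in $\h$. Hence $e(\beta)$ depends only on $\bar\beta$. It is continuous and positively homogeneous, so
\[
\Gamma=\{\bar\beta\mid\beta\in\h,\ e(\beta)\le0\}
\]
is a closed cone in $\g/\fa$.

We show that $\bar\psi(p)\notin\Gamma$. Let $\beta\in\h$ satisfy $\bar\beta=\bar\psi(p)$. Then $\la\xi,\beta\ra=|\psi(p)|^2>0$. Since $\psi(p)$ is fixed by $G_p$, we have $[\beta,\h]\subset\h\cap\fa$. Thus $(\ad\beta)^2=0$ on $\h$, and $|\beta|_\h=0$. It remains to show that $\beta^-(\g/\g_\xi)=0$.

If $\fb/\fa$ is abelian, then $(\ad\beta)^2=0$ on $\g/\fa$. Being semisimple, $\ad\beta$ vanishes on $\g/\fa$ and on its quotient $\g/\g_\xi$. If $\fb/\fa$ is compact semisimple, then $\g/\fa$ is the direct sum of $\fb/\fa$ and its centralizer. Let $X'$ be the first component of $\bar X$. Since $\bar\beta$ is dual to $\xi|_{\fb/\fa}$ for an invariant inner product,
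\[
\omega_\xi(X,[\beta,X])=\la\xi,[X',[\bar\beta,X']]\ra=|[\bar\beta,X']|^2\ge0 .
\]
So $\beta$ has no negative weights on $\g/\g_\xi$. In both cases $e(\beta)>0$.

Take a slice at $p$ so small that $\bar\psi(x)\notin\Gamma$ on it. Let $x$ be a point of the slice with $\beta=\phi_u(x)\in\g_x$, where $u>0$. Then $\beta\in\h$ and $\bar\beta=u\bar\psi(x)\notin\Gamma$. By Lemmas~\ref{constancy} and \ref{lower} we have $d(x,\beta)=d(p,\beta)\ge e(\beta)>0$. This proves the claim.\qed

\section{Riemann-Roch number of the reduced space}

We put
\[
[M_G,L_G]=[M,L]_\g\in K_0^K(M_G).
\]
If $M_G$ is compact we put $RR_K(M_G,L_G)=\ind[M_G,L_G]$. Theorem~\ref{stages} with $\fa=0$ and $\fb=\g$ gives the following.

\begin{corollary}\label{amenable}
Suppose that $\g$ is amenable. For every proper Hamiltonian action and every moment bundle $L$, the class $[M,L]\in K_0^K(M/G)$ is the push-forward of $[M_G,L_G]$. If $M/G$ is compact, then \eqref{QR} holds.
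\end{corollary}

In this section we justify the notation.

\subsection{Regular values}
Suppose that $0$ is a regular value of $\mu$. Then $G$ acts locally freely on $P=\mu^{-1}(0)$. The quotient $M_G$ is a symplectic orbifold and carries the orbifold bundle $L_G=L|_P/G$.

\begin{proposition}\label{regular}
For every equivariant bundle $L$, the class $[M,L]_\g$ is the class of the Dolbeault-Dirac operator $D_G$ of $M_G$ with coefficients in $L_G$.
\end{proposition}
\begin{proof}
We have a Hermitian splitting $TM|_P=\mathcal T\oplus\g\oplus J\g$, where $\g$ stands for the orbit directions and $\mathcal T$ is the pull-back of $TM_G$. The map $(p,y)\mapsto\exp_p(Jy_M(p))$ identifies a neighborhood of $P\times0$ in $P\times\g$ with a neighborhood of $P$ in $M$. In these coordinates $\la\mu,y\ra=\omega(y_M,Jy_M)+O(|y|^3)$. So we may take $\phi(p,y)=y$.

The quotient $\mathcal N=P\times_G\g$ is a Euclidean orbifold vector bundle over $M_G$. A $K$-invariant metric connection on it, together with the orbit directions, identifies $T(P\times\g)$ with the pull-back of $TM|_P$. By Proposition~\ref{formal} we may work on $P\times\g$ with the pulled back metric and Clifford module bundle. Invariant sections are then sections over $\mathcal N$ of the pull-back of
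\[
\wedge_\C^\bullet TM_G\otimes L_G\otimes\wedge^\bullet\mathcal N_\C .
\]

Let $f_k$ be an orthonormal basis of a fiber of $\mathcal N$, with coordinates $y_k$. Let $\varepsilon_k$ and $\iota_k$ be the exterior and interior products with $f_k$. Then $c(f_k)=\varepsilon_k-\iota_k$ and $c(Jf_k)=i(\varepsilon_k+\iota_k)$. Up to unitary equivalence and a term of order zero independent of $t$, we have $D_t=D^h+B_t$. Here $D^h$ is the horizontal lift of $D_G$, and
\[
B_t=i\sum_k\bigl(\varepsilon_k(\partial_{y_k}+ty_k)+\iota_k(\partial_{y_k}-ty_k)\bigr).
\]
The operator $B_t$ is invariant under the orthogonal group, so it anti-commutes with $D^h$. Its fiberwise kernel is spanned by the $0$-form $e^{-t|y|^2/2}$, and $B_t^2\ge2t$ on the orthogonal complement.

Let $V_t$ be the isometry given by multiplication by the normalized Gaussian. Then $D_tV_t=V_tD_G$, and as $t\to\infty$ we have
\[
\|f(t^{-1/4}D_t)-V_tf(t^{-1/4}D_G)V_t^*\|\to0,\qquad\|aV_t-V_t\,a|_{M_G}\|\to0 .
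\]
So $\alpha_t$ is asymptotic to the conjugate by $V_t$ of the asymptotic morphism which defines $[D_G]$.
\end{proof}

\subsection{Singular values}
Let $L$ be a moment bundle, and suppose that $M_G$ is compact and non-empty. We compute $RR_K(M_G,L_G)$ on an orbifold by a variant of the shift desingularization of \cite{MS}. We assume that no non-zero element of $\g$ acts trivially on a component of $M$. For connected $M$ this is no restriction. Indeed, the identity component of the kernel of the action then acts trivially on $L$, and we can divide $G$ by it.

Take an invariant neighborhood $U$ of $\mu^{-1}(0)$ whose closure is cocompact and contained in $U_\g$. Let $\pi\colon F\to U$ be the bundle of complete flags in
\[
E=TM\oplus\g_\C\oplus\C^2 .
\]
An invariant metric and connection on $E$ induce connections on the tautological line bundles $L_j$ over $F$. Let $-i\omega_j$ be their curvatures, and put $\mu_j=-i\mu^{L_j}$. Choose numbers $c_{jk}\in[1,2]$, linearly independent over $\mathbb Q$, and put
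\[
\omega_\epsilon=\pi^*\omega+\epsilon\sum_{j<k}c_{jk}(\omega_k-\omega_j),\qquad
\mu_\epsilon=\pi^*\mu+\epsilon\nu,\qquad\nu=\sum_{j<k}c_{jk}(\mu_k-\mu_j).
\]
We take the $c_{jk}$ close to $1$. The sum in $\omega_\epsilon$ is then close to the anti-canonical form, so it is K\"ahler on the fibers. For small $\epsilon>0$ the form $\omega_\epsilon$ is symplectic with moment map $\mu_\epsilon$. It tames the direct sum of $J$ and the complex structure of the fibers.

\begin{proposition}\label{singular}
For small $\epsilon>0$, zero is a regular value of $\mu_\epsilon$, the orbifold $F_G=\mu_\epsilon^{-1}(0)/G$ is compact, and
\[
RR_K(M_G,L_G)=RR_K(F_G,(\pi^*L)_G).
\]
\end{proposition}
\begin{proof}
For $y\in F$ and $\beta\in\g_y$ let $b_j$ be the weight of $\beta$ on $(L_j)_y$. At least two of the $b_j$ are zero. The weights on the vertical tangent space are $b_k-b_j$ for $j<k$. Since $U\subset U_\g$, we have $\la\pi^*\mu(y),\beta\ra=0$, and so
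\begin{equation}\label{shift}
\la\mu_\epsilon(y),\beta\ra=\epsilon\sum_{j<k}c_{jk}(b_k-b_j).
\end{equation}

Suppose that $\mu_\epsilon(y)=0$ and $\g_y\ne0$. Take $0\ne\beta\in\g_y$ with $\exp2\pi\beta=1$. The $b_j$ are integers, so \eqref{shift} forces them to be equal, and hence zero. Then $\beta$ acts trivially on $T_{\pi(y)}M$ and on a component of $M$, contrary to our assumption. Hence $0$ is a regular value.

Let $\phi_\epsilon$ be the dual of $\mu_\epsilon$ for the metric on $\g$ pulled back from $U$. The Dolbeault index of a flag manifold is the trivial representation. So by Lemma~\ref{product} the local index of $\phi_0$ on $F$, with coefficients in $\pi^*L$, is $RR_K(M_G,L_G)$.

Suppose that $\beta=\phi_\epsilon(y)\in\g_y$. Then $|\beta|^2=\epsilon\la\nu(y),\beta\ra$, which gives $|\mu(\pi(y))|\le2\epsilon|\nu(y)|$. For small $\epsilon\ge0$ such points $y$ stay in a fixed cocompact subset of $F$. Hence $F_G$ is compact, and the local index of $\phi_\epsilon$ does not depend on $\epsilon$.

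If moreover $\beta\ne0$, then \eqref{shift} is positive. Since $1\le c_{jk}\le2$, we obtain
\[
\beta^+(T_yF)\ge\sum_{j<k}\max(b_k-b_j,0)\ge\frac13\sum_{j<k}|b_k-b_j|\ge\frac23\sum_j|b_j|>0 .
\]
On the other hand $|\beta|_\g\le\sum|b_j|$, and $\beta$ acts trivially on $(\pi^*L)_y$. Hence
\[
d(y,\beta)=\beta^+(T_yF)-\tfrac12|\beta|_\g>0 .
\]
So $\phi_\epsilon$ is $G$-acyclic outside $\mu_\epsilon^{-1}(0)$. By Propositions~\ref{formal} and \ref{regular} its local index is $RR_K(F_G,(\pi^*L)_G)$.
\end{proof}

\begin{remark}
Suppose that $G$ and $M$ are compact and connected, $K$ is trivial and $L$ is prequantizing. Then our number $RR(M_G,L_G)$ agrees with that of \cite{MS}, since both are equal to $RR^G(M,L)$.
\end{remark}

\section{Invariant Riemann-Roch numbers of cocompact actions}

In this section $G$ is an arbitrary Lie group and $M/G$ is compact. Let $\fr$ be the radical of $\g$ and put $\fs=\g/\fr$. We regard $\fs^*$ as the annihilator of $\fr$ in $\g^*$, and identify it with $\fs$ by the Killing form $(\ ,\ )$.

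An element $\xi\in\fs^*$ is \emph{strongly elliptic} if its stabilizer in $\Aut(\fs)$ is compact. Equivalently, there is a Cartan decomposition $\fs=\fu\oplus\fp$ such that $\xi\in\fu$ and $\ad\xi$ is invertible on $\fp$. This decomposition is then unique. For such $\xi$ the group $G_\xi$ acts on $\g/\g_\xi$ through a compact group. We define a graded representation of $G_\xi$ by
\[
E_\xi=\{\eta\in\wedge_\C^\bullet(\g/\g_\xi)\mid X\eta=-i\la\xi,X\ra\eta\ \text{ for all }X\in\g_\xi\}.
\]
If $E_\xi\ne0$, then $-i\xi$ is a sum of distinct roots of a compact Cartan subalgebra of $\fs$. So this happens for only finitely many orbits.

Put $M_\xi=\mu^{-1}(\xi)/G_\xi$. If $\xi$ is a regular value, then $M_\xi$ is a compact symplectic orbifold and $L\otimes E_\xi$ descends to it. We denote its Riemann-Roch number by $RR_K(M_\xi,L\otimes E_\xi)$. For a singular value we use the number defined in Section~5, for the presentation of $M_\xi$ as a reduced space at zero given in Subsection~\ref{proofmain}.

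\begin{theorem}\label{main}
Let a Lie group $G$ act properly and cocompactly on $(M,\omega)$ with moment map $\mu$. Let $L$ be a $G\times K$-equivariant prequantizing line bundle, or more generally a moment bundle. Then
\[
RR_K^G(M,L)=\sum_{G\xi}RR_K(M_\xi,L\otimes E_\xi)\in R(K),
\]
where the sum is over the strongly elliptic $G$-orbits in $\fs^*$.
\end{theorem}

\begin{corollary}\label{HLcor}
In the setting of Theorem~\ref{main}, suppose that $\mu^{-1}(0)\ne\emptyset$ or that $\g$ is amenable. Then
\[
RR_K^G(M,L)=RR_K(M_G,L_G).
\]
In particular the conjecture of Hochs and Landsman holds whenever $\mu^{-1}(0)$ is non-empty.
\end{corollary}

\begin{remark}
The hypothesis of Corollary~\ref{HLcor} cannot be dropped. Let $G=PSL(2,\R)$ act on the hyperbolic plane $M$, and let $L$ be the canonical bundle, which prequantizes an invariant area form. The invariant sections of $W$ are the multiples of the area form, and they are odd. So $RR^G(M,L)=-1$, although $\mu^{-1}(0)$ is empty. In Theorem~\ref{main} the image of $\mu$ is a single orbit $G\xi$, and $E_\xi$ is an odd line. The example also shows that the condition $d>0$ in Theorem~\ref{vanishing} cannot be weakened to $d\ge0$. We do not claim it as new. As far as we know, the failure for $SL(2,\R)$ at an empty zero level was first pointed out by V.~Lafforgue.
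\end{remark}

\subsection{Image of the moment map}
For connected reductive groups and proper moment maps the following proposition is due to Paradan \cite{Pa2}. In \cite{Ho} its conclusion is taken as a hypothesis.

\begin{proposition}\label{elliptic}
Every element of $\mu(M)\cap\fs^*$ is strongly elliptic.
\end{proposition}
\begin{proof}
Let $x\in Z_\fr$, and put $\xi=\mu(x)$ and $H=G_x$. Let $\bar\h$ be the image of $\h=\g_x$ in $\fs$. Suppose that $\eta\in\fs$ is orthogonal to $\bar\h$. We claim that $\xi+\epsilon\eta\in\mu(Z_\fr)$ for small $\epsilon$ in each of the following cases.
\begin{itemize}
\item[(a)] $\eta$ is fixed by $H$.
\item[(b)] $\xi$ is semisimple and $[\xi,\eta]=0$.
\end{itemize}
The image of $d\mu_x$ is the annihilator $\h^\perp$. Near $x$ the fixed submanifold $M^H$ is mapped into $\xi+(\h^\perp)^H$, and by averaging over $H$ this map is a submersion at $x$. This gives (a). For (b) we use the local normal form of the moment map of a proper action \cite{BL}. It implies that, for every $H$-invariant complement $\fn$ of $\g_\xi$ in $\g$, the set $\mu(M)$ contains a neighborhood of $\xi$ in $\xi+(\h+\fn)^\perp$. We take for $\fn$ an $H$-invariant lift of $[\xi,\fs]$. Then $\eta\in(\h+\fn)^\perp$, which gives (b).

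Write the Jordan decomposition as $\xi=\xi_e+\xi_h+\xi_n$, with elliptic, hyperbolic and nilpotent parts. All three parts are fixed by $H$. The number $(\xi_h,\xi_h)$ is the sum of the squares of the real parts of the eigenvalues of $\ad\xi$. It defines a continuous $G$-invariant function on the cocompact set $Z_\fr$. Suppose that this function attains its maximum at $x$. The elements of $\bar\h$ are elliptic and commute with $\xi_h$, so they are orthogonal to $\xi_h$. By (a) we have $\xi+\epsilon\xi_h\in\mu(Z_\fr)$, and hence the maximum is zero. Thus no element of $\mu(Z_\fr)$ has a hyperbolic part.

Now let $x\in Z_\fr$ be arbitrary. The image of $H$ and the closure of $\exp(\R\ad\xi_e)$ generate a compact subgroup $H'$ of $\Aut(\fs)$. Choose a Cartan decomposition $\fs=\fu\oplus\fp$ preserved by $H'$. Then $\xi_e\in\fu$ and $\bar\h\subset\fu$, and the fixed subalgebra $\fs^{H'}$ is reductive in $\fs$.

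Suppose that $\xi_n\ne0$. By the Jacobson-Morozov theorem there is an $\mathfrak{sl}_2$-triple $(\xi_n,h,f)$ in $\fs^{H'}$. The element $f$ is a bracket of elements commuting with $\bar\h$, so it is orthogonal to $\bar\h$. By (a) we have $\xi+\epsilon f\in\mu(Z_\fr)$. For $\epsilon>0$ this element has the non-zero hyperbolic part $\xi_n+\epsilon f$, a contradiction. So $\xi=\xi_e$.

Finally, suppose that $0\ne\eta\in\fp$ commutes with $\xi$. By (b) we have $\xi+\epsilon\eta\in\mu(Z_\fr)$. This element has the hyperbolic part $\epsilon\eta$, again a contradiction. Hence $\ad\xi$ is invertible on $\fp$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{HLcor}]
If $0\in\mu(M)$, then $0$ is strongly elliptic. So $\fs$ is compact and $\g$ is amenable. Now apply Corollary~\ref{amenable}.
\end{proof}

\subsection{Cross-sections}
Let $\xi$ be strongly elliptic, with Cartan decomposition $\fs=\fu\oplus\fp$. The orthogonal factor $I$ in the polar decomposition of $\ad\xi|_\fp$ is a complex structure on $\fp$. We put $\sigma(\xi)=(\fu,I)$.

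Fix a value $\sigma=(\fu,I)$, and let $G_\sigma$ be its stabilizer in $G$. The image of $G$ in $\Aut(\fs)$ is an open subgroup, so the image $C$ of $G_\sigma$ is compact. Its Lie algebra $\fc=\g_\sigma/\fr$ consists of the elements of $\fu$ which commute with $I$ on $\fp$. In particular $\g_\sigma$ is amenable. The set
\[
\Sigma=\{\xi\mid\sigma(\xi)=\sigma\}=\{\xi\in\fc\mid-I\ad\xi|_\fp\text{ is positive definite}\}
\]
is a $C$-invariant open convex cone in $\fc$.

Let $\fq$ be the orthogonal complement of $\fc$ in $\fs$. For $\xi\in\Sigma$ we have $G_\xi\subset G_\sigma$, so $\omega_\xi$ is non-degenerate on $\fq$. Hence $G\times_{G_\sigma}\Sigma\to\fs^*$ is an open embedding. As $\sigma$ runs over representatives of the $G$-orbits, the images form a partition of the strongly elliptic set. Choose a $C$-fixed point $\xi_0\in\Sigma$, and regard $\fq$ as a complex representation of $C$ by means of $\omega_{\xi_0}$. Since $\Sigma$ is convex, for every $\xi\in\Sigma$ we have an isomorphism of complex $C_\xi$-representations
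\begin{equation}\label{split}
\g/\g_\xi\cong\fq\oplus\fc/\fc_\xi .
\end{equation}

Choose an equivariant linear splitting $j_x\colon\fs\to\g$ of the projection $M\times\g\to M\times\fs$. Put $\mu'(x)=\mu(x)\circ j_x\in\fs^*$. On $Z_\fr$ we have $\mu'=\mu$. By Proposition~\ref{elliptic} a small invariant neighborhood $U$ of $Z_\fr$ is a finite disjoint union of open sets
\[
G\times_{G_\sigma}N_\sigma,\qquad N_\sigma=U\cap\mu'^{-1}(\Sigma).
\]

Let $x\in Z_\fr\cap N_\sigma$. The derivative of $j$ takes values in $\fr$, on which $\mu(x)$ vanishes. Hence $d\mu'_x=d\mu_x\circ j_x$. So $T_xN_\sigma$ is the $\omega$-orthogonal complement of $j_x(\fq)\cdot x$, and the latter space is isomorphic to $(\fq,\omega_{\mu(x)})$. After shrinking $U$, each $N_\sigma$ is therefore symplectic. It is a Hamiltonian $G_\sigma$-manifold with moment map $\mu|_{\g_\sigma}$ and moment bundle $L|_{N_\sigma}$. By the convexity of $\Sigma$, and after shrinking $U$ again, its symplectic normal bundle is equivariantly isomorphic to $N_\sigma\times\fq$ as a complex bundle.

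\subsection{Proof of Theorem~\ref{main}}\label{proofmain}
By Theorem~\ref{stages} we have $RR_K^G(M,L)=\ind[M,L]_\fr$. The map which defines $[M,L]_\fr$ takes values in $\fr\subset\g_\sigma$. So Lemma~\ref{induction} gives
\begin{equation}\label{step1}
RR_K^G(M,L)=\sum_\sigma\ind[N_\sigma,L\otimes\wedge_\C^\bullet\fq]_\fr,
\end{equation}
where each class on the right is formed for the group $G_\sigma$.

We decompose $\wedge_\C^\bullet\fq$ by the Borel-Weil theorem for the possibly disconnected compact group $C$ (see \cite[Chapter~4]{DK}). Let $\zeta\in\fc^*$, and let $E$ be a representation of $C_\zeta$ on which $\fc_\zeta$ acts by $i\zeta$. Let $V(\zeta,E)$ be the Dolbeault index of the K\"ahler orbit $C\zeta$ with coefficients in $C\times_{C_\zeta}E$. The theorem says that $V(\zeta,E)$ is irreducible when $E$ is, and that every irreducible representation of $C$ arises from exactly one conjugacy class of such pairs. The dual of $V(\zeta,E)$ is $V(-\zeta,E^*)$.

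For irreducible $E$, the graded multiplicity of $V(-\xi,E)$ in $\wedge_\C^\bullet\fq$ is the graded dimension of $(\wedge_\C^\bullet\fq\otimes V(\xi,E^*))^C$. By Frobenius reciprocity this is the graded multiplicity of $E$ in $\wedge_\C^\bullet(\fq\oplus\fc/\fc_\xi)$. Let $E'_\xi$ be the part of the last representation on which $\fc_\xi$ acts by $-i\xi$. We obtain a finite sum
\[
\wedge_\C^\bullet\fq=\sum_{C\xi\subset\fc^*}V(-\xi,E'_\xi)\in R(C).
\]
By \eqref{split} we have $E'_\xi=E_\xi$ for $\xi\in\Sigma$.

The product $F_\xi=N_\sigma\times C(-\xi)$ is a Hamiltonian $G_\sigma$-manifold. The bundle $L_\xi=L\boxtimes(C\times_{C_\xi}E'_\xi)$ is a moment bundle over it. We apply Lemma~\ref{product} to the trivial bundle $N_\sigma\times C$, and then Theorem~\ref{stages} to the ideals $\fr\subset\g_\sigma$. This gives
\begin{equation}\label{step2}
\ind[N_\sigma,L\otimes\wedge_\C^\bullet\fq]_\fr
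=\sum_{C\xi}\ind[F_\xi,L_\xi]_\fr
=\sum_{C\xi}\ind[F_\xi,L_\xi]_{\g_\sigma}.
\end{equation}

Suppose that $x\in N_\sigma$ and $\mu(x)|_{\g_\sigma}\in C\xi$. Then $x\in Z_\fr$, so $\mu(x)$ lies in $\Sigma$ and in $C\xi$. Hence the zero level of $F_\xi$ is empty if $\xi\notin\Sigma$. If $\xi\in\Sigma$, the reduced space of $F_\xi$ at zero is $M_\xi$. This is the presentation referred to before Theorem~\ref{main}.

If $\xi$ is a regular value of $\mu$, the stabilizers on $\mu^{-1}(\xi)$ are finite, so $0$ is a regular value for $F_\xi$. By Proposition~\ref{regular} the corresponding term of \eqref{step2} is then the orbifold Riemann-Roch number $RR_K(M_\xi,L\otimes E_\xi)$. For singular $\xi$ it is this number by definition. It does not depend on $j$, since the splittings form a convex set and the local index is invariant under deformations.

The pairs $(\sigma,C\xi)$ with $\xi\in\Sigma$ correspond bijectively to the strongly elliptic $G$-orbits. So \eqref{step1} and \eqref{step2} give the theorem.\qed

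\end{document}
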